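\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fpt}{\mathbf{F}_p^{\times}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Kl}{Kl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On short Kloosterman sums over arbitrary intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
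Completion gives cancellation in an incomplete Kloosterman sum modulo a prime $p$ only when its length exceeds $\sqrt p$. We prove cancellation over \emph{every} interval of length $p^{1/2-o(1)}$. This holds for Kloosterman fractions, for Sali\'e sums, and for all trace functions attached to a monomial with negative or fractional exponent. We also show that every interval of length $p^{6/13+\eps}$ carries a bounded weight of positive mean against which Kloosterman fractions cancel with a power saving. As a consequence, the modular hyperbola meets all boxes of certain shapes whose area is smaller than $p^{3/2}$ by a power of $p$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $p$ be a prime, let $\vphi$ be a bounded function on $\Zz$ which oscillates modulo $p$, and let
$$
I=\{M+1,\dots,M+N\},\qquad 1\leq N\leq p.
$$
The sum
$$
S(\vphi,I)=\sum_{n\in I}\vphi(n)
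$$
is trivially $O(N)$. We ask how small $N$ may be if this bound is to be improved \emph{for all positions} $M$ of the interval. We write $e(x)=e^{2\pi ix}$ and $e_p(x)=e(x/p)$, and $\bar n$ is the inverse of $n$ modulo $p$ unless another modulus is indicated.

\subsection{The range of the completion method}

Suppose that $\vphi$ has period $p$ and that its normalized Fourier transform is bounded, as is the case for the usual trace functions. Completion then gives $S(\vphi,I)\ll\sqrt p\log p$. Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKMRRS} showed that $S(\vphi,I)=o(N)$ as soon as $N/\sqrt p\to\infty$. The function $e_p(n^2)$ shows that this is the limit without further information.

For intervals in arbitrary position, this limit has been passed for polynomial phases, for multiplicative characters \cite{Bu}, for their products \cite{HBP}, and for the Fourier transforms of these functions \cite{FKMRRS}. The simplest missing case is the Kloosterman fraction $e_p(a\bar n)$, for which Hooley \cite{Ho} conjectured square-root cancellation. When $M=0$, the method of Karatsuba \cite{Ka}, developed by Korolev \cite{Ko} and by Bourgain and Garaev \cite{BG}, saves a power of $\log p$ in very short sums. It rests on factoring the small integer $n$. For a general $M$ we know of no published estimate beyond completion; see \cite{Sh} for a survey of the related questions on modular hyperbolas.

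Sawin and Shusterman \cite{SS} come close to Hooley's conjecture over $\mathbf F_q[T]$ for large $q$. Cochrane \cite{Co} recently showed that a non-trivial multiplicative character cannot be constant on the sumset of two sets of size $10p^{2/5}$. Neither result applies to the sums considered here.

\subsection{Arbitrary intervals below this range}

Fix an integer $d\geq0$, and coprime integers $k$ and $l\geq1$ such that $k/l$ is not a non-negative integer. For $a\in\Fpt$, put
$$
K_a(x)=\sum_{\substack{y\in\Fp\\ y^l=ax^k}}e_p(y)\quad(x\in\Fpt),\qquad K_a(0)=0.
$$
The exponent $k/l=-1$ gives $e_p(a\bar x)$, and $k/l=1/2$ gives the normalized Sali\'e sums, up to a constant of modulus one. We study the functions
\begin{equation}\label{phi}
\vphi(n)=\chi(n)\,e(P(n))\,K_a(n),
\end{equation}
where $a\in\Fpt$, $\chi$ is any multiplicative character modulo $p$, and $P\in\Rr[X]$ has degree at most $d$.

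\begin{theorem}\label{th1}
Let $(\log p)^{-1/10}\leq\eta\leq1/2$. For every function \eqref{phi} and every interval $I$ of length $N\geq p^{1/2-\eta}$, we have
$$
S(\vphi,I)\ll\sqrt{\eta}\,N,
$$
where the implied constant depends only on $k$, $l$ and $d$.
\end{theorem}

In particular, $S(\vphi,I)=o(N)$ for all intervals of length $p^{1/2-o(1)}$.

Our second result gains a power of $p$ both in the range and in the bound, at the price of keeping only a positive proportion of the interval. Put
$$
A=\begin{cases}7|k|&\text{if }l=1,\\ 7|k|l^7+1&\text{if }l\geq2,\end{cases}
\qquad\theta=\frac{A-1}{2A-1}<\frac12,
$$
so that $\theta=6/13$ for Kloosterman fractions. Define the \emph{height} of $I$ by
$$
H=\min_{v\geq1}\ \max\Bigl(v,\frac pN\Bigl\|\frac{vM}p\Bigr\|\Bigr),
$$
where $v$ runs over integers and $\|\cdot\|$ is the distance to the nearest integer.

\begin{theorem}\label{th2}
Let $\eps>0$. There exist $c,\delta>0$, depending only on $k,l,d,\eps$, such that the following holds for all large $p$. Assume that either
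\begin{enumerate}
\item[(i)] $N\geq p^{\theta+\eps}$, or
\item[(ii)] $N\geq p^{3/8+\eps}$ and $H\geq p^{1+\eps}N^{-2}$.
\end{enumerate}
Then there is a function $w:I\to[0,1]$, vanishing at multiples of $p$, such that
$$
\sum_{n\in I}w(n)\geq cN,\qquad\Bigl|\sum_{n\in I}w(n)\vphi(n)\Bigr|\leq Np^{-\delta}
$$
for all functions \eqref{phi} simultaneously.
\end{theorem}

The condition on $H$ in (ii) excludes only a proportion $O(p^{-1/8})$ of the positions $M$.

\begin{remark}
These results fall well short of what is conjectured. They do not cover general trace functions, or rational phases with two finite poles. For the unweighted sum they give neither a power saving nor the bound $o(N)$ at a fixed exponent below $1/2$.
\end{remark}

Here is the idea of the proofs. If $u\equiv Mv\pmod p$, then $M+n\equiv(u+vn)\bar v$. Given a factorization $u+vn=mm'$, we may move $m$ and $m'$ independently by small multiples of $v$, and $n$ remains a small integer. Thus $I$ contains many tiny product sets. We cannot in general estimate the sum over any particular one of them. However, the sum is small unless a fraction such as $m/v$ falls in a small exceptional subset of $\Fp$, and the fractions that occur are too numerous for this to happen often. This gives Theorem~\ref{th2}.

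For Theorem~\ref{th1} we must also compare the product sets with the whole interval. The large sieve reaches divisors $m$ which are slightly too small for this purpose, and one additional small prime factor makes up the difference.

\subsection{Applications}

We first state consequences of Theorem~\ref{th1}.

\begin{corollary}[Equidistribution]\label{cor1}
For each prime $p$, let $a_p\in\Fpt$ and let $I_p$ be an interval with $p^{1/2-o(1)}\leq|I_p|\leq p$. Let $p\to\infty$.

\emph{(1)} For fixed $j\geq1$, the points $a_p\bar n^j/p$, with $n\in I_p$ prime to $p$, become equidistributed modulo $1$.

\emph{(2)} For fixed $l\geq2$, there are $(1+o(1))|I_p|$ residues $y$ such that $y^l\equiv a_pn\pmod p$ for some $n\in I_p$, and the points $y/p$ become equidistributed modulo $1$.
\end{corollary}

For $l=2$, part (2) is the equidistribution of the angles of the non-zero Sali\'e sums. The next statement extends \cite[Cor.~1.6]{FKMRRS}, which treats intervals starting at the origin with $j\leq2$, $b=0$ and $\chi$ trivial.

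\begin{corollary}[Sums of Kloosterman sums]\label{cor2}
Fix $j\geq1$. For $a\in\Fpt$ and a multiplicative character $\chi$, let
$$
\Kl(n)=\frac1{\sqrt p}\sum_{x\in\Fpt}\chi(x)e_p(a\bar x^j+nx).
$$
For every $b\in\Fp$ and every interval $I$ of length $N\geq\sqrt p\,(\log p)^{-1/40}$, we have
$$
\sum_{n\in I}\Kl(n)e_p(bn)\ll_j N(\log p)^{-1/80}.
$$
\end{corollary}

Weil's bound produces solutions of $xy\equiv a\pmod p$ in an arbitrary box when its area is somewhat larger than $p^{3/2}$. Theorem~\ref{th2} lowers this to $p^{19/13+\eps}$ for long thin boxes.

\begin{corollary}[Inverses in arbitrary intervals]\label{cor3}
For $\eps>0$ there exist $c,\delta>0$ and an integer $s$ with the following property. Let $p$ be large, let $a\in\Fpt$, and let $I\subset[1,p-1]$ be an interval of length $N\geq p^{6/13+\eps}$.

\emph{(1)} For every interval $J\subset[1,p-1]$ with $|J|\geq p^{1-\delta}$, the congruence $xy\equiv a\pmod p$ has at least $cN|J|/p$ solutions in $I\times J$.

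\emph{(2)} We have $|\sum_{n\in I}e_p(a\bar n+bn)|\leq(1-c)N$ for all $b\in\Fp$.

\emph{(3)} Every residue modulo $p$ is a sum of $s$ inverses of elements of $I$.
\end{corollary}

\subsection*{Conventions}
We write $[X]=\{1,\dots,X\}$, and $q$ always denotes a prime. Implied constants may depend on $k,l,d$, and on $\eps$ where it occurs, and $p$ is large in terms of these. In Sections~\ref{s2} and~\ref{s3} we fix $\eta$ with
$$
(\log p)^{-1/10}\leq\eta\leq1/100,
$$
and all estimates are uniform in $\eta$. We set
$$
B=\lfloor p^{\eta/(d+1)^2}\rfloor,\qquad t=\lceil\log p/\log B\rceil.
$$
Then $B\leq p^\eta$, $B^t\geq p$ and $100\leq t\ll1/\eta$. Any quantity of size $\exp(O(t\log t))$ or $(\log p)^{O(1)}$ is at most $p^{\eta/2}$.

\section{Sums over small product sets}\label{s2}

\subsection{A bilinear inequality}

For $s\geq1$, define
$$
\cN_s(X_1,\dots,X_{2s})=\prod_{\zeta_1^l=\dots=\zeta_{2s}^l=1}\Bigl(\sum_{i\leq s}\zeta_iX_i^{k/l}-\sum_{i>s}\zeta_iX_i^{k/l}\Bigr).
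$$
This is a homogeneous polynomial of degree $l^{2s-1}$ in $X_1^k,\dots,X_{2s}^k$, with integer coefficients. For a finite family $\xi=(\xi_b)$ in $\Fpt$, let $E_s(\xi)$ be the number of tuples $(b_1,\dots,b_{2s})$ such that $\cN_s(\xi_{b_1},\dots,\xi_{b_{2s}})=0$ in $\Fp$. This \emph{energy} does not change if $\xi$ is multiplied by an element of $\Fpt$.

The following lemma is the familiar double use of H\"older's inequality from \cite{Ka,BG}, with a polynomial phase added.

\begin{lemma}\label{holder}
Let $(\xi_b)$ and $(\xi'_{b'})$ be families in $\Fpt$, indexed by subsets of $[B_1]$ and of $[B]$ respectively. Let $|\alpha_b|,|\beta_{b'}|\leq1$, and let each $R_b\in\Rr[X]$ have degree at most $d$. For any $s\geq1$,
$$
\sum_{b,b'}\alpha_b\beta_{b'}e(R_b(b'))K_a(\xi_b\xi'_{b'})\ll B_1B\Bigl(p^{1+\eta}\,\frac{E_s(\xi)}{B_1^{2s}}\,\frac{E_t(\xi')}{B^{2t}}\Bigr)^{1/(2st)}.
$$
\end{lemma}

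\begin{proof}
Split both families according to their classes modulo $l$-th powers. We may then assume that $\xi_b=gz_b^l$ and $\xi'_{b'}=g'(z'_{b'})^l$, with $g,g'$ fixed. Put $x_b=z_b^k$ and $x'_{b'}=(z'_{b'})^k$. Then $K_a(\xi_b\xi'_{b'})$ is the sum of $e_p(\gamma x_bx'_{b'})$ over the at most $l$ solutions $\gamma\in\Fpt$ of $\gamma^l=a(gg')^k$. Fix $\gamma$, and call the resulting bilinear sum $\Sigma$.

By H\"older's inequality, there are $|\alpha'_b|\leq1$ such that
$$
|\Sigma|^t\leq B_1^{t-1}\sum_b\alpha'_b\Bigl(\sum_{b'}\beta_{b'}e(R_b(b'))e_p(\gamma x_bx'_{b'})\Bigr)^t.
$$
Expand the power, and group the $t$-tuples according to $Y=\sum_ix'_{b'_i}$ and the vector $\rho=(\sum_i(b'_i)^j)_{1\leq j\leq d}$. Let $\nu(\rho,Y)$ be the size of a group. There are at most $t^dB^{d(d+1)/2}\leq p^\eta$ vectors $\rho$, and $\sum_iR_b(b'_i)$ depends only on $b$ and $\rho$. Hence, with $|\alpha_{b,\rho}|\leq1$,
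\begin{align*}
|\Sigma|^t&\leq B_1^{t-1}\sum_{\rho,Y}\nu(\rho,Y)\Bigl|\sum_b\alpha_{b,\rho}e_p(\gamma x_bY)\Bigr|\\
&\leq B_1^{t-1}\Bigl(\sum\nu\Bigr)^{1-1/s}\Bigl(\sum\nu^2\Bigr)^{1/(2s)}\Bigl(\sum_{\rho,Y}\Bigl|\sum_b\alpha_{b,\rho}e_p(\gamma x_bY)\Bigr|^{2s}\Bigr)^{1/(2s)}.
\end{align*}
A relation $x_{b_1}+\dots+x_{b_s}=x_{b_{s+1}}+\dots+x_{b_{2s}}$ forces $\cN_s(\xi_{b_1},\dots,\xi_{b_{2s}})=0$, and similarly for $\xi'$. The three sums in parentheses are therefore at most $B^t$, $E_t(\xi')$ and $p^{1+\eta}E_s(\xi)$. The lemma follows.
\end{proof}

\subsection{Two estimates for the energy}

For $r\in\Fp$, let $\cE(r)$ be $B^{-2t}$ times the energy $E_t$ of the non-zero elements among $r+1,\dots,r+B$. We bound it on average by counting zeros of a rational function, in the spirit of the treatment of shifted variables by Burgess \cite{Bu} and by Friedlander and Iwaniec \cite{FI}.

\begin{lemma}\label{average}
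We have $\sum_{r\in\Fp}\cE(r)\leq p^\eta$.
\end{lemma}

\begin{proof}
There are at most $t^{2t}B^t$ tuples in $[B]^{2t}$ in which every entry is repeated. They contribute at most $pt^{2t}B^{-t}\leq t^{2t}$.

Suppose now that some entry $b$ occurs exactly once. Expand the factors of $\cN_t(X+b_1,\dots,X+b_{2t})$ as Laurent series in $(X+b)^{1/l}$ over $\overline{\mathbf F}_p$. The terms $(X+b_i)^{k/l}$ with $b_i\neq b$ are ordinary power series in $X+b$, whereas $(X+b)^{k/l}$ is not. So no factor vanishes. The rational function $\cN_t(X+b_1,\dots,X+b_{2t})$ is thus non-zero, and it has at most $(2t+1)|k|l^{2t}$ zeros. The sum in the lemma is at most $t^{2t}+(2t+1)|k|l^{2t}\leq p^\eta$.
\end{proof}

The second estimate uses Karatsuba's device \cite{Ka} of lifting a congruence between small integers to an equation.

\begin{lemma}\label{lift}
Let $\cM$ be a set of primes in $(L,2L]$, where $L>l$. Suppose that $\cM$ lies in a progression with $B_1$ terms and difference $v$, where $1\leq v<p$. If $B_1L^{A-1}\leq p^{1-\eta}$, then $E_4(\cM)\ll B_1^4$.
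\end{lemma}

\begin{proof}
It suffices to show that $\cN=\cN_4(q_1,\dots,q_8)$ is non-zero modulo $p$ when the $q_i$ belong to $\cM$ and one of them, say $q$, occurs only once.

First, $\cN\neq0$ as a rational number. Indeed, take a valuation above $q$ which gives $q$ the value $1$. In each factor of $\cN$, the term involving $q$ has valuation $k/l$. The other terms are integral at $q$ and lie in a number field unramified at $q$. So the valuation of their sum is a non-negative integer or infinite.

If $k>0$, then $\cN$ is an integer. If $k<0$, it becomes one after multiplication by $\prod_iq_i^{|k|l^7}$. In both cases this integer is $O(L^{7|k|l^7})$, which is smaller than $p$ when $l\geq2$.

If $l=1$, then $k<0$ and the integer is $\prod_iq_i^{|k|}\cdot\sum_{i\leq4}(q_i^k-q_{i+4}^k)$. Each $q_i-q_{i+4}$ is a multiple of $v$ of size at most $vB_1$. The integer is therefore $v$ times a non-zero integer of size $O(B_1L^{7|k|-1})$, and is again prime to $p$.
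\end{proof}

\section{Product sets inside an interval}\label{s3}

\subsection{The decomposition into cells}

In this section $N\leq\sqrt p$. Consider the lattice
$$
\Lambda=\{(u,v)\in\Zz^2:u\equiv Mv\ (\mathrm{mod}\ p)\}
$$
of determinant $p$, with the norm $\max(|u|/N,|v|)$. By Minkowski's theorem, its successive minima satisfy $\lambda_1\lambda_2\leq p/N$. A non-zero vector with $v=0$ has norm at least $p/N$, so that
\begin{equation}\label{minima}
\lambda_1=H\leq\sqrt{p/N},\qquad\lambda_2\leq\frac p{NH}.
\end{equation}
Call $(u,v)\in\Lambda$ \emph{reduced} if $1\leq v<p$ and $\gcd(u,v)=1$. Every primitive vector of $\Lambda$ with $1\leq v<p$ is reduced.

Let $L\geq1$, and let $(\alpha_m)$ and $(\beta_{m'})$ be sequences on $\Zz$ bounded by $1$, with $\alpha$ supported in $(L,2L]$. Given a reduced vector, a \emph{factorization} is a pair of integers $(m,m')$ such that
$$
L<m\leq2L,\qquad mm'=u+vn\quad\text{for some }n\in[N].
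$$
We shall estimate the sum over factorizations
$$
T(u,v)=\sum_{(m,m')}\alpha_m\beta_{m'}\vphi(M+n).
$$
If $mm'=u+vn$, then $m$ and $m'$ are prime to $v$, and $m$ determines $n$ modulo $m$. Hence, for any interval $J$ of length $X$,
\begin{equation}\label{count}
\#\{(m,m'):L/2<m\leq3L,\ mm'=u+vn\text{ with }n\in J\}\ll X+L.
\end{equation}

Let $B_1$ and $f$ be positive integers such that
\begin{equation}\label{cond}
2vB_1\leq L,\qquad B_1(|u|+vN)\leq LNp^{-\eta},\qquad fBL\leq Np^{-\eta}.
\end{equation}
Partition $\Zz$ into progressions $m_0+v[B_1]$, and a second time into progressions $m_0'+vf[B]$. A \emph{cell} is a product of two such progressions with $m_0m_0'\equiv u\pmod v$. Each factorization lies in exactly one cell.

For a given cell, let $\cM$ be the set of $m\in m_0+v[B_1]$ with $\alpha_m\neq0$, and let $r=m_0'\overline{vf}\in\Fp$. We call the cell \emph{good} if
$$
B_1^{-2s}E_s(\cM)\,\cE(r)\leq p^{-1-2\eta}
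$$
for $s=4$ or for $s=t$, and \emph{bad} otherwise.

\begin{lemma}\label{cells}
There is a constant $c_0\in(0,1]$, depending only on $d$, such that \eqref{cond} implies
$$
T(u,v)\ll Np^{-c_0\eta^3}+\#\{\text{factorizations in bad cells}\}.
$$
\end{lemma}

\begin{proof}
Consider a cell containing a factorization $(m,m')$. Its other points are $(m+vb,m'+vfb')$ with $|b|<B_1$ and $|b'|<B$. Their first coordinates lie in $(L/2,3L]$. Passing to such a point changes $n=(mm'-u)/v$ by
$$
m'b+fmb'+vfbb'.
$$
By \eqref{cond}, this is at most $4Np^{-\eta}$ in absolute value.

If $n$ leaves $[N]$ somewhere on the cell, then all factorizations in that cell have $n$ within $O(Np^{-\eta})$ of an end of $[N]$. By \eqref{count}, there are $O(Np^{-\eta})$ of these in all. The remaining cells that contain a factorization have $O(N)$ points in total, again by \eqref{count}.

On one of these remaining cells, write $m=m_0+vb$ and $m'=m_0'+vfb'$. Then
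$$
M+n\equiv mm'\bar v\equiv fm\,(r+b')\pmod p.
$$
So $\chi(M+n)$ is a function of $b$ times a function of $b'$, and $\vphi(M+n)=0$ if $r+b'=0$. For fixed $b$, the integer $n$ is an affine function of $b'$, so $P(M+n)$ is a polynomial in $b'$ of degree at most $d$. Lemma~\ref{holder} shows that a good cell contributes $O(B_1Bp^{-\eta/(2t^2)})$. Since $t\ll1/\eta$, summing over the cells proves the lemma.
\end{proof}

\subsection{Intervals of large height}

When $H$ is large, there are many reduced vectors of moderate norm, and we average over them.

\begin{proposition}\label{many}
Suppose that $N\leq\sqrt p$ and that $V$ satisfies
$$
V\leq Np^{-5\eta},\qquad V^3N\geq p^{3/2+4\eta},\qquad HV\geq2p/N.
$$
Let $\cW$ be the set of reduced vectors with $|u|\leq VN$ and $Vp^{-\eta}\leq v\leq V$. Then $|\cW|\gg V^2N/p$, and for $Vp^{3\eta}\leq L\leq Np^{-2\eta}$ we have
$$
\frac1{|\cW|}\sum_{(u,v)\in\cW}|T(u,v)|\ll Np^{-c_0\eta^3}.
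$$
\end{proposition}

\begin{proof}
Take a basis $e_1,e_2$ of $\Lambda$ with norms $\lambda_1,\lambda_2$. By \eqref{minima}, $\lambda_2\leq V/2$. Consider the vectors $x_1e_1+x_2e_2$ with $x_1,x_2$ coprime and $1\leq x_i\leq V/(2\lambda_i)$. Up to sign, they are distinct reduced vectors of norm at most $V$. Their number is
$$
\gg V^2/(\lambda_1\lambda_2)\geq V^2N/p\geq p^{4\eta}.
$$
The box $|u|\leq VN$, $|v|\leq Vp^{-\eta}$ contains $O(V^2Np^{-1-\eta})$ lattice points if it contains two independent ones. Otherwise it contains at most one reduced vector. This proves the lower bound for $|\cW|$.

Conditions \eqref{cond} hold with $B_1=B$ and $f=1$. By Lemma~\ref{average}, the set
$$
\cZ=\{r\in\Fp:\cE(r)>p^{-1/2-\eta}\}
$$
has at most $p^{1/2+2\eta}$ elements. A cell is good, with $s=t$, unless $m_0\bar v$ or $m_0'\bar v$ lies in $\cZ$. So for a factorization in a bad cell, $m\bar v$ or $m'\bar v$ lies in $\cZ+[B]$, a set with at most $p^{1/2+3\eta}$ elements.

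The fractions $m/v$ and $m'/v$ are in lowest terms, and their numerators are at most $N$ in absolute value. As $2NV<p$, each of them is determined by its residue modulo $p$. The same inequality shows that $v$ determines $u$. Given $(m,v)$, there are at most $N/L+1$ choices for $n$. Given $(m',v)$, there are at most $L/v+1$ choices for $m$. Both bounds are $O(N/V)$.

The number of factorizations in bad cells, summed over $\cW$, is therefore $O(p^{1/2+3\eta}N/V)$. After division by $|\cW|$, this is
$$
\ll N\,\frac{p^{3/2+3\eta}}{V^3N}\leq Np^{-\eta}.
$$
The result now follows from Lemma~\ref{cells}.
\end{proof}

\subsection{Intervals of small height}

When $H$ is small, we use a single vector and average over the step $f$ instead. This gives fewer residues $r$, and Lemma~\ref{lift} makes up the loss.

\begin{proposition}\label{one}
Suppose that $p^{2/5}\leq N\leq\sqrt p$. Let $(u,v)$ be a reduced vector of norm $H$, and let $\alpha$ be supported on primes. If
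$$
L^2N^2\geq p^{1+14\eta}H^3\quad\text{and}\quad L^A\leq pH,
$$
then $T(u,v)\ll Np^{-c_0\eta^3}$.
\end{proposition}

\begin{proof}
The hypotheses give $L\geq Hp^{7\eta}$. Since $H\leq p^{3/10}$ and $A\geq7$, they also give $L\leq p^{13/70}$. Put
$$
B_1=\Bigl\lfloor\frac{Lp^{-\eta}}{2H}\Bigr\rfloor,\qquad F=\frac{Np^{-2\eta}}{2L}\geq p^{1/10}.
$$
Conditions \eqref{cond} hold for every prime $f\in(F,2F]$.

Lemma~\ref{lift} gives $E_4(\cM)\ll B_1^4$ for every cell. A cell is therefore good unless $\cE(r)>B_1^4p^{-1-3\eta}$. By Lemma~\ref{average}, there is a set $\cZ'\subset\Fp$, independent of $f$, with
$$
|\cZ'|\leq p^{1+5\eta}B_1^{-4}\ll p^{1+9\eta}H^4L^{-4},
$$
such that $m'\overline{vf}\in\cZ'$ for every factorization in a bad cell. We count these factorizations on average over $f$.

The $n\in[N]$ with $|u+vn|\leq HNp^{-\eta}$ form an interval of length $O(Np^{-\eta})$. Indeed, if $|u|\leq2vN$ then $H\leq2v$, and otherwise $|u+vn|\geq HN/2$. By \eqref{count}, such $n$ account for $O(Np^{-\eta})$ factorizations. All the others satisfy
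$$
\frac{HNp^{-\eta}}{2L}\leq|m'|\leq\frac{2HN}L.
$$
A given $m'$ in this range occurs in at most $N/|m'|+1\ll Lp^\eta/H$ factorizations, and it has $O(1)$ prime divisors larger than $F$. In particular, there are $O(N)$ triples $(m,m',f)$ with $f\mid m'$.

If $f\nmid m'$, then $m'/f$ is in lowest terms. It is determined by its residue modulo $p$, because
$$
\frac{8HNF}L=\frac{4HN^2p^{-2\eta}}{L^2}<p.
$$
Thus the number of factorizations in bad cells is, on average over $f$,
$$
\ll Np^{-\eta}+\frac{\log p}F\Bigl(N+|\cZ'|\frac{Lp^\eta}H\Bigr)\ll Np^{-\eta}+\frac{p^{1+12\eta}H^3\log p}{L^2N}\ll Np^{-\eta}.
$$
We conclude by averaging Lemma~\ref{cells} over $f$.
\end{proof}

\section{Proofs of the main results}

\subsection{Unweighted sums: Proof of Theorem~\ref{th1}}

We extract a prime factor by means of Ramar\'e's identity, as in \cite{MR}.

\begin{lemma}\label{ramare}
Let $\mathcal A$ be a progression with $X$ terms, all prime to its difference $v$, where $1\leq v<p$. Let $\log p\leq Q_1<Q_2\leq\sqrt X$. Let $\omega(m)$ be the number of primes in $(Q_1,Q_2]$ dividing $m$, and put $\beta_m=1/(1+\omega(m))$. Then
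$$
\sum_{x\in\mathcal A}\Bigl|1-\sum_{\substack{qm'=x\\ Q_1<q\leq Q_2}}\beta_{m'}\Bigr|\ll X\,\frac{\log Q_1}{\log Q_2}.
$$
\end{lemma}

\begin{proof}
The inner sum lies in $[0,1]$. It equals $1$ unless $\omega(x)=0$, or $q^2\mid x$ for some $q\in(Q_1,Q_2]$. The second case occurs $O(X/Q_1+Q_2)$ times, which is acceptable. By the upper bound sieve \cite[Ch.~6]{IK}, the first occurs
$$
\ll X\prod_{\substack{Q_1<q\leq Q_2\\ q\nmid v}}\Bigl(1-\frac1q\Bigr)\ll X\,\frac{\log Q_1}{\log Q_2}
$$
times. The primes dividing $v$ affect the product only by a bounded factor, because $Q_1\geq\log p$.
\end{proof}

Put $\sigma=\sqrt\eta$. We may assume that $\sigma\leq1/(100A)$, since otherwise the trivial bound suffices. By cutting $I$ into pieces, we may also assume that
$$
p^{1/2-\eta}\leq N\leq3p^{1/2-\eta}.
$$
Note that $p^{-c_0\eta^3}$ is smaller than any fixed negative power of $\log p$, whereas $\sigma\geq(\log p)^{-1/20}$.

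\medskip
\emph{Case 1: $H\leq p^\sigma$.} Let $(u,v)$ be reduced of norm $H$. Apply Lemma~\ref{ramare} to the progression $u+v[N]$, with $Q_1=p^{2\sigma}$ and $Q_2=p^{1/A}$. Up to an error $O(\sigma N)$, this writes $S(\vphi,I)$ as a sum of $O(\log p)$ sums $T(u,v)$. In each of them $\alpha$ is supported on primes and $Q_1\leq L\leq Q_2$. We have $L^A\leq p$ and
$$
L^2N^2\geq p^{1+4\sigma-2\eta}\geq p^{1+14\eta}H^3.
$$
So Proposition~\ref{one} gives $S(\vphi,I)\ll\sigma N$.

\medskip
\emph{Case 2: $H>p^\sigma$.} The hypotheses of Proposition~\ref{many} hold for $V=Np^{-\sigma/2}$. Let $\cW$ be the corresponding set of vectors, and put $G=Vp^{-3\eta}\geq p^{1/3}$. Let $g$ run over the primes in $(G,2G]$, and define
$$
\kappa=\sum_g\frac1g\asymp\frac1{\log p},\qquad
\Sigma=\frac1{|\cW|}\sum_{(u,v)\in\cW}\ \sum_g\sum_{\substack{n\in[N]\\ g\mid u+vn}}\vphi(M+n).
$$
We evaluate $\Sigma$ in two ways.

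Let $\Phi(x)=\sum_{n\in[N]}\vphi(M+n)e(nx)$. The innermost sum in $\Sigma$ is empty if $g\mid v$, which happens for at most one $g$ for each $v$. Otherwise it equals
$$
\frac1g\sum_{j\bmod g}\Phi(j/g)\,e(ju\bar v/g),
$$
where $\bar v$ is taken modulo $g$. The terms with $j=0$ contribute $\kappa S(\vphi,I)+O(N/G)$ to $\Sigma$.

For the other terms, the large sieve \cite[Ch.~7]{IK} gives
$$
\sum_g\sum_{j\neq0}|\Phi(j/g)|^2\ll(N+G^2)N\ll G^2N.
$$
For distinct vectors $(u,v)$ and $(u',v')$ in $\cW$, the integer $uv'-u'v$ is non-zero and at most $p^2$ in absolute value. It is thus divisible by $O(1)$ primes $g$. By orthogonality,
$$
\sum_g\sum_{j\bmod g}\Bigl|\sum_{(u,v)\in\cW,\ g\nmid v}e(ju\bar v/g)\Bigr|^2\ll G^2|\cW|+G|\cW|^2.
$$
By Cauchy's inequality, the terms with $j\neq0$ contribute
$$
\ll G\sqrt{N/|\cW|}+\sqrt{GN}\ll p^{1/2-3\eta}+Np^{-\sigma/4}.
$$
Consequently
\begin{equation}\label{first}
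\Sigma=\kappa S(\vphi,I)+O(Np^{-\eta}).
\end{equation}

For the second evaluation, fix $(u,v)$ and $g\nmid v$. The integers of the form $(u+vn)/g$, with $n\in[N]$, make up a progression with difference $v$. Its terms are prime to $v$, and there are $N/g+O(1)\geq p^{\sigma/2}$ of them. Apply Lemma~\ref{ramare} to this progression with $Q_1=p^{6\eta}$ and $Q_2=p^{\sigma/5}$. The error is $O(\sigma N/g)$, so that
$$
\Sigma=\frac1{|\cW|}\sum_{(u,v)\in\cW}\ \sum_{n\in[N]}\ \sum_{mm'=u+vn}\alpha_m\beta_{m'}\vphi(M+n)+O(\kappa\sigma N).
$$
Here $\alpha$ is the indicator function of the products $gq$ with $Q_1<q\leq Q_2$; these products are distinct because $Q_2<G$. They lie between $Vp^{3\eta}$ and $Vp^{\sigma/5}\leq Np^{-2\eta}$. Proposition~\ref{many}, applied in dyadic ranges, yields
$$
\Sigma\ll Np^{-c_0\eta^3}\log p+\kappa\sigma N.
$$
Comparing with \eqref{first}, we get $S(\vphi,I)\ll\sigma N$. This proves Theorem~\ref{th1}. \qed

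\subsection{Weighted sums: Proof of Theorem~\ref{th2}}

Put $\tau=1-2\theta=1/(2A-1)$. Decreasing $\eps$ preserves the hypotheses, so we assume that $\eps\leq\tau/4$. We take $\eta=\eps/100$.

If (i) holds, we cut $I$ into pieces of length between $p^{\theta+\eps}$ and $3p^{\theta+\eps}$, and treat each piece separately. We may therefore assume that $N\leq\sqrt p$, and that either (ii) holds, or (i) holds and $H<p^{1+\eps}N^{-2}$. In each case we choose a set $\cW$ of reduced vectors and a range $(L_1,L_2]$.

If (ii) holds, take $V=Np^{-6\eta}$. Then
$$
V^3N\geq p^{3/2+4\eps-18\eta},\qquad HV\geq p^{1+\eps-6\eta}/N,
$$
so Proposition~\ref{many} applies. We take its set $\cW$, with $L_1=Np^{-3\eta}$ and $L_2=Np^{-2\eta}$.

In the other case, $H\leq p^\tau$ and $N^2\geq p^{1-\tau+2\eps}$, and $N\geq p^{6/13}$. Let $\cW$ consist of one reduced vector of norm $H$, and put $L_2=(pH)^{1/A}$ and $L_1=L_2p^{-\eta}$. Since $\tau(4-2/A)=2/A$, we have
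$$
\frac{L_1^2N^2}{pH^3}\geq p^{2/A-\tau+2\eps-2\eta}H^{-(3-2/A)}\geq p^{2\eps-2\eta}\geq p^{14\eta}.
$$
So Proposition~\ref{one} applies for all $L\in[L_1,L_2]$.

In both cases, we have $v\leq L_1$ and $|u+vn|<p$ for $(u,v)\in\cW$ and $n\in[N]$. Moreover $\log L_1\gg\log p$, $L_2=p^\eta L_1$ and $L_2\leq Np^{-\eta}$. Define
$$
w_0(M+n)=\frac1{|\cW|}\sum_{(u,v)\in\cW}\#\{q\in(L_1,L_2]:q\mid u+vn\}
$$
if $p\nmid M+n$, and $w_0(M+n)=0$ otherwise. Since $u+vn\neq0$ when $p\nmid M+n$, we have $w_0\leq\log p/\log L_1\ll1$. By Mertens' theorem,
$$
\sum_{n\in I}w_0(n)\geq\sum_{L_1<q\leq L_2}\Bigl(\frac Nq-2\Bigr)\gg N.
$$
Finally, we split the range of $q$ dyadically and apply Proposition~\ref{many} or~\ref{one} with $\beta=1$. This gives
$$
\sum_{n\in I}w_0(n)\vphi(n)\ll Np^{-c_0\eta^3}\log p.
$$
A suitable constant multiple of $w_0$ is the required weight. \qed

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor1}]
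Part (1) follows from Weyl's criterion and Theorem~\ref{th1}, with $(k,l)=(-j,1)$ and $\eta\to0$.

In part (2), the number of $y$ is $\sum_{\psi^l=1}\sum_{n\in I_p}\psi(a_pn)+O(1)$. By Burgess's bound \cite{Bu}, this is $(1+o(1))|I_p|$. The Weyl sum of frequency $h\neq0$ is $\sum_{n\in I_p}K_{a_ph^l}(n)+O(1)$, with $k=1$. By Theorem~\ref{th1}, it is $o(|I_p|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Let $\vphi(x)=\chi(x-b)e_p(a(x-b)^{-j}+Mx)$ for $x\neq b$, and $\vphi(b)=0$. Its Fourier transform is
$$
\widehat\vphi(n)=p^{-1/2}\sum_{x\in\Fp}\vphi(x)e_p(nx)=\Kl(M+n)e_p(b(M+n)).
$$
By Weil's bound, $C=\max(\|\vphi\|_\infty,\|\widehat\vphi\|_\infty)\asymp1$. If $N>\sqrt p(\log p)^2$, completion gives the result.

Otherwise we use the transfer principle \cite[Th.~1.2]{FKMRRS}. For $2\leq N\leq p/2$, it states that $\sum_{n\in[N]}\widehat\vphi(n)\ll CN^{1/2}p^{1/4}\Delta^{1/2}$, where
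$$
\Delta=\frac1{\sqrt p}+\max_{1\leq X\leq p/2}\frac{|\sum_{1\leq x\leq X}\vphi(x)|+|\sum_{1\leq x\leq X}\vphi(-x)|}{C\max(X,p/N)}.
$$
Take $\eta=(\log p)^{-1/10}$ in Theorem~\ref{th1}. The numerator is then $O(X(\log p)^{-1/20}+p^{1/2-\eta})$, and hence $\Delta\ll(\log p)^{-1/20}$. Since $p^{1/4}\leq N^{1/2}(\log p)^{1/80}$, the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Apply Theorem~\ref{th2} with $(k,l,d)=(-1,1,1)$. Let $w$ be the resulting weight, $\delta_1$ the resulting exponent, and $W=\sum_nw(n)\gg N$.

For (1), expand the indicator function of $J$ in additive characters modulo $p$. Its coefficients have $\ell^1$-norm $O(\log p)$. So the number of solutions, counted with weight $w(x)\leq1$, is
$$
W|J|/p+O(Np^{-\delta_1}\log p).
$$
We may take $\delta=\delta_1/2$.

For (2), write $1=(1-w)+w$. This bounds the sum by $N-W+Np^{-\delta_1}$.

For (3), let $\lambda\in\Fp$, and count the solutions of $\bar n_1+\dots+\bar n_s=\lambda$ with weight $w(n_1)\cdots w(n_s)$. By orthogonality, this count differs from $W^s/p$ by at most $N^sp^{-s\delta_1}$. It is positive for $s=\lceil2/\delta_1\rceil$ and large $p$.
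\end{proof}

\end{document}
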